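\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\begin{document}

\title[Random Dirac operator]
{Sharp lower bound for the conductivity of the random Dirac operator on $\mathbb R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conductivity of massless Dirac particles in the plane, in a
random electric potential of any strength and at any energy, satisfies
\[
\sigma\ge\frac{1}{\pi}\,\frac{e^2}{h}.
\]
The constant is optimal. It follows that the motion is at least diffusive in
every energy interval.
\end{abstract}
\maketitle

Let $N\ge1$, and let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices, acting on the
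first factor of $\C^2\otimes\C^N$. A massless particle in the plane, with $N$
Dirac cones, has the Hamiltonian
\[
H=-i\tau_1\frac{\partial}{\partial x_1}-i\tau_2\frac{\partial}{\partial x_2}+V(x)
\qquad\text{on } L^2(\R^2;\C^{2N}).
\]
The potential $V(x)$ is a Hermitian matrix which commutes with time reversal,
$\Theta\psi=\tau_2\bar\psi$. For $N=1$ this just says that $V(x)$ is a real
number. We take $V$ random, stationary under $\Z^2$, with
$\E\sup_{\Lambda}\|V\|^5<\infty$ for the unit cell $\Lambda=[0,1)^2$. This
allows bounded alloy-type potentials and smooth Gaussian fields of any strength.
Since $H$ almost commutes with slowly varying cutoffs, it is self-adjoint on its
maximal domain. The case $N=1$ describes one valley of graphene, and odd $N$ is
the standard model for the surface of a strong topological insulator
\cite{FKM}.

The problem is whether, for odd $N$, disorder can localize the particle, and if
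not, how small it can make the conductivity. At the Dirac point of a single
clean cone the conductivity is $e^2/\pi h$, a value known as the minimal
conductivity \cite{F,LFSG}. Physicists have predicted since 2007 that there is
no localization at any energy or any disorder \cite{OGM,NKR}, and in
simulations disorder raises the conductivity above $e^2/\pi h$ \cite{BTBB}. See
\cite{RKS} for a heuristic lower bound of order $e^2/h$. In one dimension,
delocalization for an odd number of channels is a theorem \cite{SS,BC}. In
higher dimensions, index theory excludes localization of boundary states in
other symmetry classes \cite{PS}, and for the random Landau Hamiltonian it
gives an energy near each Landau level with transport exponent at least $1/4$
\cite{GKS}. We know of no earlier proof that the conductivity of $H$ stays
bounded away from zero.

Our method comes from the note of Kozma and Sidoravicius \cite{KS} on the
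Lorentz mirror model. They roll the plane into a cylinder of odd width. Closed
rays pair up the edges of a cross-section, so one edge is left over, whatever
the mirrors are. Homogeneity turns this edge into a density, and locality
carries the estimate back to the plane. We take the same three steps. The
pairing is now the fact that an antisymmetric matrix has even rank, which Ando
and Suzuura \cite{AS} applied to the reflection matrix of a nanotube. We apply
it to a different operator, which has a leftover vector at every point of the
plane, and we count these vectors by a curvature estimate.

Write $G=(H-E-i\eta)^{-1}$ for $E\in\R$ and $\eta>0$, and $\|\cdot\|_q$ for the
Schatten norms. If $X_j$ is the position operator then $[X_j,G]=-iG\tau_jG$.
The Kubo--Greenwood conductivity at energy $E$ and broadening $\eta$, averaged
over the two directions and measured in units of $e^2/h$, is
\[
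\sigma(E,\eta)=\eta^2\sum_{j=1}^2\E\|G\tau_jG\one_\Lambda\|_2^2
=\eta^2\,\E\int_\Lambda\int_{\R^2}|x-y|^2\,\|G(x,y)\|_2^2\,dx\,dy .
\]
The displacement up to time $t$ is
$\Delta_j(t)=X_j(t)-X_j=\int_0^te^{iuH}\tau_je^{-iuH}du$. For a bounded interval
$I$ with spectral projection $P=\one_I(H)$, the mean square displacement per
unit area is $D_I(t)=\sum_j\E\|\Delta_j(t)P\one_\Lambda\|_2^2$.

\begin{thm*}
Let $N$ be odd. Then for all $E\in\R$ and $\eta>0$,
\begin{equation}\label{main}
\sigma(E,\eta)\ge\frac1\pi ,
\end{equation}
and for every bounded interval $I$,
\begin{equation}\label{diff}
\liminf_{T\to\infty}\frac1{T^2}\int_0^\infty e^{-t/T}D_I(t)\,dt\ge\frac{2|I|}{\pi^2}.
\end{equation}
\end{thm*}

\begin{proof}
For \eqref{main} we absorb $E$ into $V$, so that $E=0$. Suppose first that $V$
is a fixed bounded potential which is periodic, with a square period cell $Q$.
We will show that
\begin{equation}\label{per}
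\eta^2\sum_j\|G\tau_jG\one_Q\|_2^2\ge\frac{|Q|}{\pi}.
\end{equation}
A dilation changes $V$ and $\eta$ but not the ratio of the two sides, so let the
period be $2\pi$. After a Fourier transform, $G$ is a direct integral of
operators $G(k)$ on $\ell^2(k+\Z^2;\C^{2N})$, where $k\in\T=\R^2/\Z^2$. Identify
nearby fibres by translation, and write $\partial_j$ for derivatives in
momentum. Then $V$ acts by a convolution which does not depend on $k$, and
$\partial_jG=-G\tau_jG$. So \eqref{per} reads
\begin{equation}\label{bloch}
\eta^2\sum_j\int_\T\|\partial_jG(k)\|_2^2\,dk\ge4\pi .
\end{equation}

We make the fibres finite-dimensional by letting the kinetic energy blow up at a
finite momentum, a device due to Stacey \cite{St}. Fix a smooth
$\chi_0:[0,\infty)\to[0,1]$ which equals $1$ near $0$ and vanishes on
$[1/3,\infty)$. For an integer $K\ge1$ let $\chi(p)=\chi_0(|p|/K)$, and let
$g=g_K$ be multiplication by
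\[
g_K(p)=\chi(p)\bigl(\tau_1p_1+\tau_2p_2-i\eta\chi(p)\bigr)^{-1}.
\]
This function is smooth and $g-g^*=2i\eta g^*g$. If $(1+Vg)\varphi=0$ in some
fibre then $\langle\varphi,g\varphi\rangle$ is real, so $g\varphi=0$ and hence
$\varphi=0$. As $g$ has finite rank in each fibre, we may define
\[
G_K=g(1+Vg)^{-1}=(1+gV)^{-1}g,\qquad U=1+2i\eta G_K .
\]
Both are smooth in $k$. The identity for $g$ gives
$G_K-G_K^*=2i\eta G_K^*G_K$, so $U$ is unitary and $\|G_K\|\le1/\eta$.

Let $g_\infty$ be the free resolvent, which corresponds to $\chi\equiv1$. We
have
\begin{align*}
G_K-G&=(1-G_KV)(g_K-g_\infty)(1-VG),\\
\partial_jG_K&=(1-G_KV)(\partial_jg_K)(1-VG_K),
\end{align*}
and the second formula also holds for $G$ and $g_\infty$. The functions $g_K$
and $g_\infty$ agree for $|p|\le cK$. Outside this disc they are $O(|p|^{-1})$
and their gradients are $O(|p|^{-2})$, uniformly in $K$. Hence $g_K\to g_\infty$
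uniformly and $\partial_jg_K\to\partial_jg_\infty$ in $L^2(\R^2)$, and so
$\int_\T\|\partial_jG_K-\partial_jG\|_2^2\to0$. It is therefore enough to prove,
for each $K$, that
\begin{equation}\label{energy}
\int_\T\bigl(\|\partial_1U\|_2^2+\|\partial_2U\|_2^2\bigr)\,dk\ge16\pi .
\end{equation}
Now $U$ is the identity on momenta $|p|\ge K/3$. We may thus restrict it to the
square $[-K/2,K/2]^2$ and glue this square into the torus $\T_K=\R^2/K\Z^2$,
without changing \eqref{energy}. Functions $\T_K\to\C^{2N}$ are the sections of a
flat Hermitian bundle $\mathcal E$ over $\T$, whose fibre at $k$ is
$\ell^2((k+\Z^2)/K\Z^2;\C^{2N})$. The operator $U$ is a smooth unitary
automorphism of $\mathcal E$.

Here is the parity argument. Let $Z=i\partial_1-\partial_2$, which is
$X_1+iX_2$ written in momentum variables, and for $a\in\C$ let
\[
S_a=U(Z-a)+(Z-a)U=2U(Z-a)+[Z,U].
\]
We claim that \emph{the kernel of $S_a$ has odd dimension, for every $V$ and
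every $a$.} Since $Z$ is elliptic and $[Z,U]$ has order zero, $S_a$ is a Fredholm
operator between the Sobolev spaces $H^{1/2}(\T_K)$ and $H^{-1/2}(\T_K)$, and its
kernel consists of smooth functions. Time reversal acts by
$(\Theta\psi)(p)=\tau_2\overline{\psi(-p)}$. It is antiunitary, it has
$\Theta^2=-1$, and it commutes with $V$. It conjugates $g$ and $Z-a$ to their
adjoints, and hence does the same to $G_K$, $U$ and $S_a$. Therefore the bilinear
form $\beta(\varphi,\psi)=\langle\Theta\varphi,S_a\psi\rangle$ on $H^{1/2}$ is
antisymmetric:
\[
\beta(\varphi,\psi)=\langle\Theta S_a\varphi,\psi\rangle
=\langle\Theta\psi,\Theta^2S_a\varphi\rangle=-\beta(\psi,\varphi).
\]
Its null space is $\ker S_a$.

The parity of the dimension of this null space is stable under small
antisymmetric perturbations. This is the mod $2$ index of \cite{AtS}, and we
recall the proof. Let $W$ be a closed complement of $\ker S_a$. By antisymmetry
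and the Fredholm property, $\beta$ identifies $W$ with its dual, and so does every
nearby antisymmetric form $\beta'$. The whole space is then the direct sum of $W$
and its $\beta'$-orthogonal complement $W'$, and $\dim W'=\dim\ker S_a$. The null
space of $\beta'$ equals that of its restriction to $W'$, and this restriction
has even rank. This proves stability. Replacing $(V,a)$ by $(\theta V,\theta a)$,
$0\le\theta\le1$, moves $\beta$ continuously in norm. So we need only check the
claim for $V=0$ and $a=0$.

In that case $U$ is a multiplication operator, and $J=\tau_3U$ is given by
\[
J=n_1\tau_1+n_2\tau_2+n_3\tau_3,\qquad
n(p)=\frac{\bigl(2\eta\chi p_2,\,-2\eta\chi p_1,\,|p|^2-\eta^2\chi^2\bigr)}
{|p|^2+\eta^2\chi^2}\in S^2 .
\]
The map $n:\T_K\to S^2$ has degree $\pm1$, because the south pole has the single
preimage $p=0$, which is a regular point. Hence the projections
$\Pi_\pm=(1\pm J)/2$ define two line bundles over $\T_K$ of opposite degrees
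$\pm1$, each taken $N$ times. Further,
\[
\tfrac12U^*S_0=\tfrac12(Z+JZJ)=\Pi_+Z\Pi_++\Pi_-Z\Pi_- ,
\]
and the two summands are, up to a constant, Cauchy--Riemann operators on these
bundles. By the Riemann--Roch theorem, a holomorphic line bundle of degree $1$
on a torus has a one-dimensional space of holomorphic sections, while one of
degree $-1$ has only the zero section. So $\dim\ker S_0=N$, which is odd. The
claim is proved.

Next we count the vectors that parity has left over. For each $a\in\C$ pick a
nonzero $\psi_a\in\ker S_a$, and regard it as a section of $\mathcal E$. Put
$A_j=U^*\partial_jU$ and $\nabla_j=\partial_j+\frac12A_j$. This unitary
connection is familiar from the theory of harmonic maps \cite{H}. The equation
$S_a\psi_a=0$ becomes
\begin{equation}\label{eig}
i(\nabla_1+i\nabla_2)\psi_a=a\psi_a .
\end{equation}
Let $r$ be the maximum over $k\in\T$ of the dimension of the span of
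$\{\psi_a(k):a\in\C\}$. Choose $a_1,\dots,a_r$ so that
$s=\psi_{a_1}\wedge\dots\wedge\psi_{a_r}$ is not identically zero.

The section $s$ must vanish somewhere. Otherwise, by the maximality of $r$, we
could write every $\psi_a$ as $\sum_lc_l\psi_{a_l}$ with smooth functions $c_l$
on $\T$, and \eqref{eig} would give $Zc_l=(a-a_l)c_l$. But $Z$ has only
countably many eigenvalues on $\T$. For all $a$ outside a countable set we would
get $\psi_a=0$, a contradiction.

We now show that a zero of $s$ forces \eqref{energy}. Since
$\partial_1A_2-\partial_2A_1=-[A_1,A_2]$, the curvature is
$F=[\nabla_1,\nabla_2]=-\frac14[A_1,A_2]$. With $A=A_1+iA_2$ this says
$8iF=A^*A-AA^*$. So for every orthogonal projection $\Pi$ in a fibre,
\begin{equation}\label{curv}
\tr(i\Pi F)\le\tfrac18\tr A^*A
=\tfrac18\bigl(\|\partial_1U\|_2^2+\|\partial_2U\|_2^2\bigr).
\end{equation}
Extend $\nabla$ to $\bigwedge^r\mathcal E$ and put $\nabla_j'=\nabla_j+i\alpha_j$,
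where $\alpha_1,\alpha_2$ are the real and imaginary parts of $a_1+\dots+a_r$.
The constants do not affect the curvature, and \eqref{eig} gives
$(\nabla_1'+i\nabla_2')s=0$. Applying $\nabla_1'-i\nabla_2'$ we get
$(\nabla_1'^{\,2}+\nabla_2'^{\,2})s=-iFs$, where $F$ acts on the wedge product as
a derivation. Hence, wherever $s\ne0$,
\[
(\partial_1^2+\partial_2^2)\log|s|
=-\frac{\langle s,iFs\rangle}{|s|^2}
+2\,\frac{|s|^2|\nabla_1's|^2-|\langle s,\nabla_1's\rangle|^2}{|s|^4}
\ge-\tr(i\Pi F),
\]
where $\Pi$ projects onto the span of $\psi_{a_1}(k),\dots,\psi_{a_r}(k)$. On a
surface, every smooth Cauchy--Riemann operator has local frames of solutions
\cite[\S5]{AB}. In such a frame for $\nabla_1'+i\nabla_2'$ the components of $s$
are holomorphic in $k_1+ik_2$. So the zeros of $s$ are isolated, and near a zero
$\zeta$ the function $\log|s|$ is $m\log|k-\zeta|$ plus a smooth function, with
$m\ge1$. Each zero thus gives the Laplacian of $\log|s|$ a point mass of at least
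$2\pi$. This Laplacian has total mass zero on $\T$, so by \eqref{curv},
\[
0\ge2\pi-\frac18\int_\T\bigl(\|\partial_1U\|_2^2+\|\partial_2U\|_2^2\bigr)\,dk .
\]
This is \eqref{energy}, and \eqref{per} follows.

To return to the random potential we use the locality of the resolvent. Let $V'$
be the periodic extension of $V$ from $Q=[0,L)^2$, with $L$ an integer, and let
$G'$ be the corresponding resolvent. Fix a unit cell $\Lambda'\subset Q$ of the
integer grid, at distance $d$ from $\partial Q$, and set
\[
w(x)=e^{\eta\operatorname{dist}(x,\Lambda')/4},\qquad
M=1+\sup_x\,w(x)^{-1/4}\bigl(\|V(x)\|+\|V'(x)\|\bigr).
\]
Below, $C$ does not depend on $L$, on $\Lambda'$ or on the realization of $V$. On
each cell $V'$ is a copy of $V$ on some cell, so bounding the supremum by a sum
over cells gives $\E M^5\le C$. We need two estimates, valid for $0\le b\le2$ and
for both $G$ and $G'$:
\begin{equation}\label{CT}
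\|w^bGw^{-b}\|\le2/\eta,\qquad \|w^{b-1/2}Gw^{-b}\|_4\le CM .
\end{equation}
The first is the Combes--Thomas bound. It holds because conjugation by $w^b$
changes $H$ by an operator of norm at most $\eta/2$ (truncate $w$ and pass to the
limit). For the second, let $\varphi=Gw^{-b}u$. Then
\[
(H-V-i\eta)\,w^{b-1/4}\varphi
=w^{-1/4}u-w^{-1/4}Vw^b\varphi+[H,w^{b-1/4}]\varphi ,
\]
which has norm at most $CM\|u\|$. So $w^{b-1/4}Gw^{-b}$ is $g_\infty$ times an
operator of norm at most $CM$. And $\|w^{-1/4}g_\infty\|_4\le C$, by the
inequality $\|f_1(x)f_2(p)\|_4\le C\|f_1\|_{L^4}\|f_2\|_{L^4}$
\cite[Theorem 4.1]{S}. This proves \eqref{CT}.

Since $w=1$ on $\Lambda'$, we can factor
\begin{equation}\label{fact}
G\tau_jG\one_{\Lambda'}=(Gw^{-1})\,\tau_j\,(wGw^{-2})\one_{\Lambda'} .
\end{equation}
By \eqref{CT} and H\"older's inequality, its Hilbert--Schmidt norm is at most
$CM^2$. In particular $\sigma$ is finite. For $b=1,2$ the resolvent identity
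gives
\[
w^{b-1}(G-G')w^{-b}
=\bigl(w^{b-1}Gw^{1/2-b}\bigr)\bigl(w^{-1/2}(V'-V)\bigr)\bigl(w^bG'w^{-b}\bigr).
\]
As $V=V'$ on $Q$, the middle factor has norm at most $Me^{-\eta d/16}$. So
replacing $G$ by $G'$ changes the squared Hilbert--Schmidt norm of \eqref{fact}
by at most $CM^5e^{-\eta d/16}$. Sum over the $L^2$ cells of $Q$, apply
\eqref{per} to $V'$, and take expectations. By stationarity we get
$L^2\sigma\ge L^2/\pi-CL$, and letting $L\to\infty$ proves \eqref{main}.

It remains to deduce \eqref{diff}. For a random operator $Y$ which is covariant
under $\Z^2$, write $\tn Y^2=\E\|Y\one_\Lambda\|_2^2$. Stationarity gives
$\tn{Y^*}=\tn Y$. Hence multiplying $Y$ on either side by a covariant contraction
does not increase $\tn Y$. Also $\tn P<\infty$, because the bound on \eqref{fact}
holds with the identity in place of $\tau_j$. We have
\[
\int_0^\infty e^{i(E+i\eta)t}e^{-itH}\Delta_j(t)\,dt=-G\tau_jG ,
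\]
so for $\eta=1/(2T)$ Plancherel's theorem gives
\begin{equation}\label{planch}
\frac1{T^2}\int_0^\infty e^{-t/T}D_I(t)\,dt
=\frac2\pi\int_\R\eta^2\sum_j\tn{G\tau_jGP}^2\,dE .
\end{equation}
Fix $\delta>0$, let $I_\delta$ be the set of $E\in I$ at distance more than
$\delta$ from the ends of $I$, and put $P^\perp=1-P$. Then
\[
\tn{G\tau_jGP}^2=\tn{G\tau_jG}^2-\tn{PG\tau_jGP^\perp}^2
-\tn{P^\perp G\tau_jGP^\perp}^2 .
\]
For $E\in I_\delta$ the second term is at most $\delta^{-2}\tn{PG}^2$, and
$\int_\R\tn{PG}^2dE=\pi\eta^{-1}\tn P^2$. The third term is at most a constant
times $\sigma(0,1)$, since $P^\perp G(H-i)$ is bounded uniformly in
$E\in I_\delta$ and $\eta$. So by \eqref{main} the right side of \eqref{planch}
is at least $2|I_\delta|/\pi^2-O(\eta)$. Let $T\to\infty$ and then $\delta\to0$.
\end{proof}

\noindent Remarks
\begin{enumerate}
\item The constant in \eqref{main} is attained when $N=1$ and $V\equiv E$, for
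every $\eta$. Indeed, with $\chi\equiv1$ the map $n$ is an inverse stereographic
projection, so $\int_{\R^2}|\nabla n|^2=8\pi$, and
$\sigma=(8\pi^2)^{-1}\int_{\R^2}|\nabla n|^2=1/\pi$. The minimal conductivity is
therefore the true minimum over all potentials and energies.

\item The theorem is false for even $N$. When $N=2$, the constant potential
$V=\tau_3\otimes\tau_2$ commutes with $\Theta$ and opens the gap $(-1,1)$, so
$\sigma(0,\eta)\to0$ as $\eta\to0$. It is also false without time reversal, as
$N=1$, $V=\tau_3$ shows.

\item Randomness was used only to average over cells. For a single bounded
potential, the proof shows that the average of
$\eta^2\sum_j\|G\tau_jG\one_{\Lambda'}\|_2^2$ over the cells of any $L\times L$
square is at least $1/\pi-C/L$. Here $C$ depends only on $N$, $\eta$ and
$\sup\|V-E\|$.

\item Let $f$ be bounded, of bounded support, and equal to $1$ on $I$. The bound
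\eqref{diff} also holds for the usual moment
$\E\|\,|X|e^{-itH}f(H)\one_\Lambda\|_2^2$. Indeed, $X_j(t)=X_j+\Delta_j(t)$, so
either this moment is infinite for all $t$, or its square root is at least
$D_I(t)^{1/2}-O(1)$. Thus there is no interval of dynamical localization, and the
transport exponent is at least $1/2$ at every energy.

\item Just as the bound of \cite{KS} does not produce an infinite ray, ours does
not show that the spectrum of $H$ is continuous. Nor does it give the logarithmic
growth of the conductivity with the length scale that is seen in
\cite{BTBB,NKR}. We leave both questions open.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AS} T. Ando and H. Suzuura, \emph{Presence of perfectly conducting
channel in metallic carbon nanotubes}, J. Phys. Soc. Japan 71 (2002), 2753--2760.
\bibitem{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over
Riemann surfaces}, Phil. Trans. Roy. Soc. London A 308 (1983), 523--615.
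\bibitem{AtS} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic
operators V}, Ann. of Math. 93 (1971), 139--149.
\bibitem{BTBB} J. H. Bardarson, J. Tworzyd\l o, P. W. Brouwer and C. W. J.
Beenakker, \emph{One-parameter scaling at the Dirac point in graphene}, Phys.
Rev. Lett. 99 (2007), 106801.
\bibitem{BC} A. Bols and C. Cedzich, \emph{Absolutely continuous edge spectrum of
topological insulators with an odd time-reversal symmetry}, arXiv:2203.05474.
\bibitem{F} E. Fradkin, \emph{Critical behavior of disordered degenerate
semiconductors II}, Phys. Rev. B 33 (1986), 3263--3268.
\bibitem{FKM} L. Fu, C. L. Kane and E. J. Mele, \emph{Topological insulators in
three dimensions}, Phys. Rev. Lett. 98 (2007), 106803.
\bibitem{GKS} F. Germinet, A. Klein and J. H. Schenker, \emph{Dynamical
delocalization in random Landau Hamiltonians}, Ann. of Math. 166 (2007),
215--244.
\bibitem{H} N. J. Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere},
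J. Differential Geom. 31 (1990), 627--710.
\bibitem{KS} G. Kozma and V. Sidoravicius, \emph{Lower bound for the escape
probability in the Lorentz mirror model on $\mathbb Z^2$}, arXiv:1311.7437.
\bibitem{LFSG} A. W. W. Ludwig, M. P. A. Fisher, R. Shankar and G. Grinstein,
\emph{Integer quantum Hall transition: an alternative approach and exact
results}, Phys. Rev. B 50 (1994), 7526--7552.
\bibitem{NKR} K. Nomura, M. Koshino and S. Ryu, \emph{Topological delocalization
of two-dimensional massless Dirac fermions}, Phys. Rev. Lett. 99 (2007), 146806.
\bibitem{OGM} P. M. Ostrovsky, I. V. Gornyi and A. D. Mirlin, \emph{Quantum
criticality and minimal conductivity in graphene with long-range disorder}, Phys.
Rev. Lett. 98 (2007), 256801.
\bibitem{PS} E. Prodan and H. Schulz-Baldes, \emph{Bulk and boundary invariants
for complex topological insulators}, Springer, 2016.
\bibitem{RKS} Z. Ringel, Y. E. Kraus and A. Stern, \emph{Strong side of weak
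topological insulators}, Phys. Rev. B 86 (2012), 045102.
\bibitem{SS} C. Sadel and H. Schulz-Baldes, \emph{Random Dirac operators with
time reversal symmetry}, Comm. Math. Phys. 295 (2010), 209--242.
\bibitem{S} B. Simon, \emph{Trace ideals and their applications}, second edition,
Amer. Math. Soc., 2005.
\bibitem{St} R. Stacey, \emph{Eliminating lattice fermion doubling}, Phys. Rev. D
26 (1982), 468--472.
\end{thebibliography}

\end{document}
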